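\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Laurent polynomial progressions in subsets of finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the polynomial Szemer\'edi theorem in prime fields to a class of rational functions. If $P_1,\dots,P_m\in\F_p[y,y^{-1}]$ have bounded degree, vanish at $y=1$, and have distinct nonzero parts of positive degree, then every dense subset of $\F_p$ contains $\gg p^2$ progressions $x,x+P_1(y),\dots,x+P_m(y)$. The length is arbitrary, and the $P_i$ are not assumed to be linearly independent.
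\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be a large prime. The polynomial Szemer\'edi theorem of Bergelson and Leibman~\cite{BL} implies that if $P_1,\dots,P_m\in\Z[y]$ have a common integer zero, then every dense subset of $\F_p$ contains a nontrivial progression
\begin{equation}\label{prog}
x,x+P_1(y),\dots,x+P_m(y).
\end{equation}
The progression may have any length, and its terms may satisfy linear or higher degree relations, as those of an arithmetic progression do.

When the $P_i$ are linearly independent, one can count the progressions~(\ref{prog}) with a power-saving error. This was shown by Bourgain and Chang~\cite{BC} for $x,x+y,x+y^2$, and by Peluse for all progressions of three terms~\cite{P1} and then of any length~\cite{P2}. The three-term exponent was improved in~\cite{DLS} and~\cite{Le}. Explicit bounds for some dependent families are due to Kuca~\cite{Ku} and to Altman and Sawhney~\cite{AS}, among others.

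In a field it is just as natural to let the $P_i$ be rational functions, and here far less is known. Bourgain and Chang~\cite{BC} treated $x,x+y,x+1/y$. Hong and Lim~\cite{HL} extended the theorem of~\cite{P1} to two rational functions with $1,P_1,P_2$ linearly independent, and Lim~\cite{Li} did the same for corners. Hong~\cite{Ho} considered longer configurations in which the $P_i$ are polynomials in a single rational function. Both of the main tools of~\cite{BL} break down once a second pole is present. The PET induction of Bergelson~\cite{Be} does not terminate, since $1/y$ is not annihilated by differencing, and the polynomial van der Waerden theorem does not apply.

In this paper we prove a theorem of Bergelson--Leibman type for rational functions with two poles, which we place at $0$ and $\infty$. A Laurent polynomial $P=\sum_{|k|\leq d}a_ky^k$ will be said to have \emph{degree at most $d$}, and its \emph{positive part} is $P^+:=\sum_{k\geq 1}a_ky^k$.

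\begin{theorem}\label{main1}
For all $m,d\in\N$ and $\delta>0$ there exists $c>0$ such that the following holds for every prime $p$. Let $P_1,\dots,P_m\in\F_p[y,y^{-1}]$ have degree at most $d$ and satisfy $P_1(1)=\dots=P_m(1)=0$, and suppose that $P_1^+,\dots,P_m^+$ are distinct and nonzero. If $A\subset\F_p$ and $|A|\geq\delta p$, then
\[
\#\{(x,y)\in\F_p\times\F_p^*:x,x+P_1(y),\dots,x+P_m(y)\in A\}\geq cp^2.
\]
\end{theorem}

All but $O_{m,d}(p)$ of these progressions have distinct terms. For distinct nonzero polynomials the condition on the $P_i^+$ is automatic, so Theorem~\ref{main1} contains the polynomial Szemer\'edi theorem in $\F_p$. It places no condition on the terms of negative degree. For example, after replacing $y$ by $1+y$, it shows that dense sets contain grids
\[
\Big\{x+ay^2+b\,\frac{y^3}{1+y}:0\leq a,b\leq k\Big\}
\]
for every $k$. The condition on the $P_i^+$ is also automatic for distinct nonzero real trigonometric polynomials vanishing at $1$. Putting $u=(y+y^{-1})/2$ and $v=(y-y^{-1})/(2\sqrt{-1})$, we find that if $Q_1,\dots,Q_m\in\Z[u,v]$ are \emph{any} polynomials vanishing at $(1,0)$ and $p\equiv1\pmod 4$, then dense subsets of $\F_p$ contain $\gg p^2$ progressions
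\[
x,x+Q_1(u,v),\dots,x+Q_m(u,v)\qquad\text{with }u^2+v^2=1.
\]

We will deduce Theorem~\ref{main1} from a removal lemma. Call $P_0,\dots,P_m$ \emph{separated} if $P_0^+,\dots,P_m^+$ are distinct.

\begin{theorem}\label{main2}
For all $m,d\in\N$ and $\ve>0$ there exists $c>0$ such that the following holds for every prime $p$. Let $P_0,\dots,P_m\in\F_p[y,y^{-1}]$ be separated and of degree at most $d$, and let $A_0,\dots,A_m\subset\F_p$. If the system
\begin{equation}\label{system}
x+P_i(y)\in A_i\qquad(i=0,\dots,m)
\end{equation}
has fewer than $cp^2$ solutions $(x,y)\in\F_p\times\F_p^*$, then one can delete at most $\ve p$ elements from each $A_i$ so that no solution remains.
\end{theorem}

To obtain Theorem~\ref{main1}, take $P_0=0$, $A_i=A$ and $\ve=\delta/(m+2)$. After any such deletion some $x$ still belongs to every $A_i$, and $(x,1)$ is a solution. For systems of linear equations, the removal lemma is due to Green~\cite{Gr}, Shapira~\cite{Sh}, and Kr\'al', Serra, and Vena~\cite{KSV}.

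Our proof uses compactness and gives no explicit value of $c$. We also do not treat functions with three or more poles, or families that are not separated. The obstacle in the latter case is described at the end of Section~\ref{2}.

The proof has two main steps. The first shows that Gowers norms control the number of solutions of~(\ref{system}), without ever differencing a negative power of $y$. The substitution $y\mapsto y/\ell$, for a prime $\ell$, preserves the count. It introduces a new denominator into the terms of positive degree, while it only multiplies the other terms by integers of size $\ell^{O(1)}$. We use this asymmetry to show that the dual functions of the progression can be reconstructed from a very sparse random sample of values. They therefore have too little entropy to correlate with a Gowers uniform function. The idea of sampling goes back to work of Katz and Trevisan~\cite{KT} on locally decodable codes, which were linked to arithmetic patterns by Bri\"et, Dvir, and Gopi~\cite{BDG}. Dilation invariance plays a related role in the theory of strongly stationary systems~\cite{Fr}.

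The second step is an equidistribution theorem for periodic nilsequences evaluated at Laurent polynomials modulo $p$. We show that such an orbit equidistributes in a homogeneous set that \emph{all} of its points approach. This is what lets the single value $y=1$ influence the count. The proof rests on a measure rigidity statement for the action of $\Q^*$ on an adelic nilmanifold. For the abelian case of such statements, see Einsiedler and Lindenstrauss~\cite{EL}.

Section~\ref{2} contains the sampling argument and Section~\ref{3} the equidistribution theorem. In Section~\ref{4} we combine them with the inverse theorem for the Gowers norms to prove Theorem~\ref{main2}.

\section{The sampling argument}\label{2}

\subsection{Notation}
We write $\E_{x\in S}$ for the average over a finite set $S$, and $\|f\|_{U^s}$ for the Gowers norms on $\F_p$, which are nondecreasing in $s$. Given $P_0,\dots,P_m$, set
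\[
\Lambda(f_0,\dots,f_m):=\E_{x\in\F_p,y\in\F_p^*}\prod_{i=0}^mf_i(x+P_i(y)).
\]
We will work with sequences of primes $p=p_n\to\infty$, and with polynomials, sets and functions that depend on $n$. This dependence is usually suppressed. We fix a nonprincipal ultrafilter on $\N$. Limits in $n$, the symbol $o(1)$, and the phrase ``for most $n$'' refer to this ultrafilter. The letter $\ell$ always denotes a prime.

The aim of this section is the following result.

\begin{theorem}\label{control}
Let $P_0,\dots,P_m\in\F_p[y,y^{-1}]$ be separated and of degree at most $d$, and let $f_0,\dots,f_m:\F_p\to[-1,1]$. If for some $i$ we have $\|f_i\|_{U^s}=o(1)$ for every fixed $s$, then $\Lambda(f_0,\dots,f_m)=o(1)$.
\end{theorem}

We will use the corresponding fact for ordinary polynomials.

\begin{proposition}\label{pet}
For all $k,d\in\N$ there exist $s\in\N$ and $\beta>0$ such that if $p>d$, the polynomials $Q_1,\dots,Q_k\in\F_p[y]$ have degree at most $d$ and nonconstant differences, and $f:\F_p\to[-1,1]$, then
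\[
\Big|\E_{x,y\in\F_p}\prod_{j=1}^kf(x+Q_j(y))\Big|\ll_{k,d}\|f\|_{U^s}^\beta+p^{-\beta}.
\]
\end{proposition}

This is the standard output of PET induction; see Proposition 2.2 of~\cite{P2}. It is stated there for fixed integer polynomials, but the proof is uniform in the coefficients. Indeed, the number of steps is bounded in terms of $k$ and $d$, each step discards $O_{k,d}(1)$ values of the differencing parameter, and the estimate for the final linear progression requires only that its slopes be distinct.

We will also need a form of Hoeffding's inequality.

\begin{lemma}\label{hoeffding}
Let $X_1,\dots,X_J$ be random variables with values in $[-1,1]$ such that $|\E\prod_{j\in S}X_j|\leq2^{-J}$ for every nonempty $S\subset\{1,\dots,J\}$. Then for every finite nonempty $\mathcal A\subset[-1,1]^J$,
\[
\E\max_{a\in\mathcal A}\Big|\frac1J\sum_{j=1}^Ja_jX_j\Big|\leq\Big(\frac{2\log(4|\mathcal A|)}{J}\Big)^{1/2}.
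\]
\end{lemma}
\begin{proof}
Let $\theta>0$. We have $e^{\theta t}\leq\cosh\theta+t\sinh\theta$ for $|t|\leq1$. Expanding the product of these bounds gives
\[
\E\exp\Big(\pm\theta\sum_ja_jX_j\Big)\leq2(\cosh\theta)^J\leq2e^{J\theta^2/2}.
\]
By Jensen's inequality, $\theta\,\E\max_a|\sum_ja_jX_j|\leq\log(4|\mathcal A|)+J\theta^2/2$. Now optimize in $\theta$.
\end{proof}

\subsection{The limiting system and its dual functions}
Fix data as in Theorem~\ref{control}. The ultraproduct $\F$ of the fields $\F_p$ has characteristic zero, and the $P_i$ define separated elements of $\F[y,y^{-1}]$. Let $L$ be the additive group generated by the individual terms $a_ky^k$ of $P_0,\dots,P_m$, and let $V$ be its $\Q$-span. Write $V=V_+\oplus V_-$ and $v=v^++v^-$, where $V_+$ is spanned by the terms with $k\geq1$ and $V_-$ by those with $k\leq0$. Set $L_\pm:=L\cap V_\pm$, and fix bases of these two lattices. Coordinates, denominators and the norm $|v|$ refer to these bases.

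Represent each $v\in V$ by a sequence of Laurent polynomials over $\F_p$ of degree at most $d$. For uniformly random $(x,y)\in\F_p\times\F_p^*$, the array $\omega(i,v)=f_i(x+v(y))$ is a random point of the compact metrizable space
\[
\Omega:=[-1,1]^{\{0,\dots,m\}\times V}.
\]
Let $\mu$ be the weak limit of its law. The changes of variables $x\mapsto x+v(y)$ and $y\mapsto\lambda y$ show that $\mu$ is preserved by the maps
\[
(T^v\omega)(i,u):=\omega(i,u+v)\quad\text{and}\quad(S^\lambda\omega)(i,u):=\omega(i,u(\lambda y)),
\]
for $v\in V$ and $\lambda\in\Q_{>0}$. Let $\I$ be the $\sigma$-algebra of sets invariant under every $S^\lambda$. All functions on $\Omega$ will be real-valued, and we write $g[v]:=g\circ T^v$. Since $T^vS^\lambda=S^\lambda T^{v(\lambda y)}$, we have
\begin{equation}\label{scale}
g[v]\circ S^\lambda=g[v(\lambda y)]\qquad\text{for }g\in L^\infty(\I).
\end{equation}

For $g_0,\dots,g_m\in L^\infty(\I)$, define
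\[
\Lambda_\mu(g_0,\dots,g_m):=\int\prod_{j=0}^mg_j[P_j]\,d\mu
\quad\text{and}\quad
D_i:=\E\Big(\prod_{j\neq i}g_j[P_j-P_i]\,\Big|\,\I\Big).
\]
We call $D_i$ a \emph{dual function}. It satisfies
\begin{equation}\label{dual}
\Lambda_\mu(g_0,\dots,g_m)=\int g_iD_i\,d\mu.
\end{equation}
The coordinate functions $\mathbf f_j(\omega):=\omega(j,0)$ lie in $L^\infty(\I)$, and
\[
\Lambda_\mu(\mathbf f_0,\dots,\mathbf f_m)=\lim\Lambda(f_0,\dots,f_m).
\]

\subsection{Reconstructing dual functions}
Set $r:=\dim V_-$ and $t_0:=2mdr+1$. For a large parameter $N$, put $\rho:=N^{-1/2m}$, and choose disjoint sets $\PP_1,\dots,\PP_{t_0}$ of primes in $[N,2N]$, each of size at least $N^{3/4}$. Let $U_t$ be the group of all $v\in V$ such that no prime of $\PP_t$ divides the denominator of $v^+$.

Let $\xi_t:V\to\{0,1\}$ be a random function that is constant on the cosets of $U_t$ and equals $1$ on each coset independently with probability $\rho$. We take $\xi_1,\dots,\xi_{t_0}$ and $\omega$ to be independent. The group $V$ acts by translation on $\xi=(\xi_1,\dots,\xi_{t_0})$, preserving its law. For a function $\tilde g$ of $(\xi,\omega)$, we write $\tilde g[v]$ for its translate in both variables.

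\begin{definition}\label{rec}
Let $0\leq t\leq t_0$. A function $g\in L^\infty(\I)$ is \emph{$t$-recoverable} if for every $\ve>0$ there exist a constant $C$ and a measurable $\phi:\Omega\to\N$ with finite range that have the following property. For all large $N$, there are a finite set $\Sigma\subset V$ and a function $\tilde g$ of $(\xi,\omega)$ such that
\begin{enumerate}[(a)]
\item every $v\in\Sigma$ lies in $U_{t'}$ for all $t<t'\leq t_0$, and satisfies $v^-\in L_-$ and $|v^-|\leq CN^d$;
\item $\tilde g$ is determined by the values
\[
\xi_1(v),\ \dots,\ \xi_t(v),\ \text{ and }\ \xi_1(v)\cdots\xi_t(v)\phi[v]\qquad(v\in\Sigma);
\]
\item $\E|g-\tilde g|\leq\ve$.
\end{enumerate}
\end{definition}

Thus $\tilde g$ reads $\phi[v]$ only at a proportion $\rho^t$ of the sites $v$. By truncating, we may always assume that $|\tilde g|\leq\|g\|_\infty$. Finitely many $t$-recoverable functions admit a common $\phi$, $C$ and $\Sigma$. It follows that the $t$-recoverable functions form a unital algebra that is closed under bounded $L^1$ limits. This algebra is therefore $L^\infty(\I_t)$ for some $\sigma$-algebra $\I_t\subset\I$. Taking $\Sigma=\{0\}$ shows that $\I_0=\I$.

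\begin{proposition}\label{duals}
Every dual function is $t_0$-recoverable.
\end{proposition}
\begin{proof}
Let $1\leq t\leq t_0$, and suppose that all dual functions are $(t-1)$-recoverable. By~(\ref{dual}), $\Lambda_\mu$ does not change when any one $g_j$ is replaced by $\E(g_j|\I_{t-1})$. Since~(\ref{dual}) determines $D_i$, such a replacement does not change $D_i$ either. So it suffices to show that $D_i$ is $t$-recoverable when the $g_j$ are $(t-1)$-recoverable and bounded by $1$.

Let $\ve>0$. Take approximations $\tilde g_j$, bounded by $1$, as in Definition~\ref{rec}, with a common $\phi$ and a common set $\Sigma\ni0$. For $j\neq i$ and $b\in\N$, set
\[
v_{j,b}:=P_j(y/b)-P_i(y/b).
\]
The group $\Q_{>0}$ has F\o lner sets contained in $\N$. So by the mean ergodic theorem and~(\ref{scale}), there is a finite set $\Phi\subset\N$, independent of $N$, such that
\begin{equation}\label{met}
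\Big\|D_i-\E_{u\in\Phi}\prod_{j\neq i}g_j[v_{j,bu}]\Big\|_{L^1(\mu)}\leq\ve
\end{equation}
when $b=1$. Composing with $S^{1/b}$ gives~(\ref{met}) for all $b\in\N$. Define
\[
W_b:=\rho^{-m}\prod_{j\neq i}\xi_t(v_{j,b})\quad\text{and}\quad
\tilde D:=\E_{\ell\in\PP_t,u\in\Phi}W_{\ell u}\prod_{j\neq i}\tilde g_j[v_{j,\ell u}].
\]
We verify Definition~\ref{rec} for $\tilde D$ and the set $\Sigma'$ of all $v_{j,\ell u}+v$ with $j\neq i$, $\ell\in\PP_t$, $u\in\Phi$ and $v\in\Sigma$.

The denominator of $v_{j,b}^+$ divides $b^d$, while $v_{j,b}^-$ lies in $L_-$ and has norm $O(b^d)$. This gives (a) once $N>\max\Phi$. For (b), note that $\tilde g_j[v_{j,\ell u}]$ affects $\tilde D$ only if $\xi_t(v_{j,\ell u})=1$. In that case $\xi_t=1$ on all of $v_{j,\ell u}+\Sigma$, because $\Sigma\subset U_t$. Hence every value read by $\tilde g_j[v_{j,\ell u}]$ is available.

For (c) we use separation. If $j\neq j'$, then $(P_j-P_{j'})^+$ is a fixed nonzero element of $L_+$, so $\ell$ divides the denominator of $(P_j-P_{j'})^+(y/\ell u)$ when $N$ is large. On the other hand, $\ell$ does not divide the denominator of $v_{j',\ell'u'}^+$ if $\ell'\neq\ell$. Thus the $m$ elements $v_{j,\ell u}$ lie in distinct cosets of $U_t$, and none of these cosets contains a $v_{j',\ell'u'}$ with $\ell'\neq\ell$. It follows that $W_{\ell u}$ has mean $1$ and variance at most $\rho^{-m}=N^{1/2}$, and is independent of $W_{\ell'u'}$ for $\ell'\neq\ell$.

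The functions $g_j$ and $\tilde g_j$ do not depend on $\xi_t$. So replacing every $\tilde g_j$ by $g_j$ changes $\tilde D$ by at most $m\ve$ in $L^1$. Replacing every $W_{\ell u}$ by $1$ then causes a further change of at most $(N^{1/2}/|\PP_t|)^{1/2}\leq N^{-1/8}$ in $L^2$. Together with~(\ref{met}), this gives
\[
\E|D_i-\tilde D|\leq(m+1)\ve+N^{-1/8}.
\]
As $\ve$ was arbitrary, $D_i$ is $t$-recoverable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{control}]
By~(\ref{dual}) and Proposition~\ref{duals}, it suffices to show that $\int\mathbf f_i\,g\,d\mu=0$ whenever $g$ is $t_0$-recoverable and $|g|\leq1$. Let $\ve>0$, and take $\phi$, $\Sigma$ and $\tilde g$ as in Definition~\ref{rec}, with $|\tilde g|\leq1$. Choose a large box $B$ in the lattice generated by $L_+$ and $\Sigma^+$, so that $|B|\geq N$ and $|B+\Sigma^+|\leq2|B|$. By translation invariance,
\[
\Big|\int\mathbf f_i\,g\,d\mu\Big|\leq\ve+\E_\xi\int\big|\E_{v\in B}\mathbf f_i[v]\,\tilde g[v]\big|\,d\mu.
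\]

Distinct elements of $B$ are polynomials with nonconstant difference. By Proposition~\ref{pet}, the integral of $\prod_{v\in B'}\mathbf f_i[v]$ therefore vanishes for every nonempty $B'\subset B$.

Let $R(\xi)$ be the number of $w\in B+\Sigma$ with $\xi_1(w)\cdots\xi_{t_0}(w)=1$. For fixed $\xi$, the vector $(\tilde g[v])_{v\in B}$ takes at most $|\phi(\Omega)|^{R(\xi)}$ values. Moreover,
\[
\E_\xi R(\xi)\leq\rho^{t_0}|B+\Sigma^+||\Sigma^-|\ll\rho^{t_0}N^{dr}|B|=N^{-1/2m}|B|,
\]
with an implied constant independent of $N$. Lemma~\ref{hoeffding} and Jensen's inequality now give
\[
\Big|\int\mathbf f_i\,g\,d\mu\Big|\leq\ve+O(N^{-1/4m}).
\]
Let $N\to\infty$ and then $\ve\to0$.
\end{proof}

Separation cannot be dropped from this argument. Consider the family $0,y,y^{-1},y+y^{-1}$, and the random array whose value at $ay+by^{-1}$ is $\zeta_a\zeta'_b$, where the $\zeta_a$ and $\zeta_b'$, for $a,b\in\Q$, are independent uniform signs. Its law is invariant under translation and scaling, and all of its correlations along $V_+$ vanish. Nevertheless $\Lambda_\mu=1$.

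\section{Equidistribution}\label{3}

The goal of this section is Theorem~\ref{equi}, which describes the distribution of Laurent polynomial orbits on nilmanifolds. We work adelically, so that division by integers makes sense.

\subsection{Preliminaries}
The letters $G$ and $H$ will denote unipotent algebraic groups over $\Q$. The exponential map identifies $G$ with its Lie algebra $\mathfrak g$, and a map into $G$ is a (Laurent) polynomial if its logarithm is. After fixing a basis of $\mathfrak g$, we obtain subgroups $G(\Z_p)$ for all large $p$.

Let $\A$ be the ring of adeles of $\Q$, let $\A_f$ be its finite part, and let $\psi$ be the standard character of $\A/\Q$. We regard $G(\R)$ and each $G(\Q_\ell)$ as subgroups of $G(\A)$. Note that $G(\Z_p)$ shrinks to the identity in $G(\A)$ as $p\to\infty$. We use the following standard facts, for which~\cite{PR} and~\cite{Ra} are general references.
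\begin{enumerate}[(i)]
\item The space $[G]:=G(\A)/G(\Q)$ is compact and metrizable, and has a unique $G(\A)$-invariant probability measure $m_G$. For every place $v$, the set $G(\Q_v)G(\Q)$ is dense in $G(\A)$.
\item A surjective homomorphism $\pi:G\to G'$ has a polynomial section over $\Q$. The map $[G]\to[G']$ sends $m_G$ to $m_{G'}$, and its fibers are the orbits of $(\ker\pi)(\A)$. Averaging over the fibers preserves continuity and commutes with translations.
\item If $K\subset G(\A_f)$ is a compact open subgroup and $\Gamma=G(\Q)\cap K$, then $K\backslash[G]=G(\R)/\Gamma$. Every quotient of a connected, simply connected nilpotent Lie group by a lattice $\Gamma$ arises in this way. Here $K=\prod_\ell K_\ell$ is the closure of $\Gamma$, and $K_\ell=G(\Z_\ell)$ for large $\ell$.
\item The subgroup of $G(\Q_\ell)$ generated by one-parameter subgroups $\exp(\Q_\ell X)$ is the exponential of the Lie algebra generated by the $X$.
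\end{enumerate}

A \emph{homogeneous set} is a set $Y=\kappa[H]\subset[G]$ with $H$ a subgroup of $G$ and $\kappa\in G(\A)$. The group $L_Y:=\kappa H(\A)\kappa^{-1}$ acts transitively on $Y$ and preserves a unique probability measure $m_Y$. This group depends only on $Y$. Indeed, if $\kappa[H]=\kappa'[H']$, then $\kappa'=\kappa h\gamma$ with $h\in H(\A)$ and $\gamma\in G(\Q)$, so that $[H]=[\gamma H'\gamma^{-1}]$. Since $G(\R)\cap H(\A)G(\Q)=H(\R)$, it follows that $H=\gamma H'\gamma^{-1}$.

\begin{theorem}\label{equi}
Let $h=h_n:(\Z_p^*)^2\to G(\Q_p)$ be Laurent polynomial maps of bounded degree, with arbitrary coefficients in $\Q_p$. There is a homogeneous set $Y\subset[G]$ such that
\begin{enumerate}[(a)]
\item $\sup_z\dist(h(z)G(\Q),Y)=o(1)$, and
\item for Haar random $z\in(\Z_p^*)^2$, the law of $h(z)G(\Q)$ converges to $m_Y$.
\end{enumerate}
\end{theorem}

The proof uses the following form of the Mautner phenomenon; compare~\cite{Mo}.

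\begin{lemma}\label{mautner}
Let $\mathcal X$ be a set of rational elements of $\mathfrak h$, and let $H_1$ be the normal subgroup of $H$ that they generate. If $F\in L^2([H])$ is fixed by $\exp(\Q_\ell X)$ for one prime $\ell$ and all $X\in\mathcal X$, then $F$ descends to $[H/H_1]$.
\end{lemma}
\begin{proof}
By (iv), the one-parameter subgroups of $H(\Q_\ell)$ that fix $F$ make up a group $U=\exp\mathfrak u$. Suppose that $U$ is not normal, and let $U'=\exp\mathfrak u'$ be its normalizer. By nilpotency, the normalizer of $U'$ has larger dimension than $U'$, so it contains elements $a_k\notin U'$ with $a_k\to1$.

The group $a_kUa_k^{-1}$ lies in $U'$ but not in $U$. It therefore contains some $\exp(\Q_\ell X_k)$, where $X_k$ has norm one in $\mathfrak u'/\mathfrak u$. Every element of $a_kUa_k^{-1}$ moves $F$ by at most $2\|a_kF-F\|_2$, which tends to zero. Pass to a subsequence along which $X_k$ converges modulo $\mathfrak u$ to some $X\notin\mathfrak u$. The map $U'/U\to L^2([H])$ sending $aU$ to $aF$ is continuous, so $\exp(\Q_\ell X)$ fixes $F$. This is a contradiction.

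Thus $U$ is normal, and $F$ is fixed by $H_1(\Q_\ell)$. By the density statement in (i), this group acts ergodically on every fiber of $[H]\to[H/H_1]$.
\end{proof}

\subsection{Invariant measures}
By a \emph{character} of $H$ we mean a homomorphism to the additive group, defined over $\Q$. Suppose that the Lie algebra $\mathfrak h=\bigoplus_{w\in\Z}\mathfrak h_w$ is graded. Then $\lambda\in\Q^*$ acts on $\mathfrak h_w$ by $\lambda^w$. This gives an automorphism $\alpha_\lambda$ of $H$, which acts on $[H]$ and preserves $m_H$. Every character is a sum $\eta=\sum_w\eta_w$, where $\eta_w$ is a character of \emph{weight} $w$, meaning that it vanishes on $\mathfrak h_{w'}$ for $w'\neq w$.

\begin{proposition}\label{rigid}
Suppose that $H$ has no nonzero character of weight zero. Let $\nu$ be a probability measure on $[H]$ that is invariant under every $\alpha_\lambda$ and satisfies $\int\psi\circ\eta\,d\nu=0$ for every character $\eta\neq0$. Then $\nu=m_H$.
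\end{proposition}
\begin{proof}
The hypotheses pass to quotients by graded normal subgroups, and they are preserved if the grading is reversed. Fix a homogeneous basis of $\mathfrak h$. For sufficiently divisible $M\in\N$, the points with coordinates in $M\Z_\ell$ form a group $K_\ell$ for every $\ell$. Put $K=\prod_\ell K_\ell$. As $M$ varies, the $K$-invariant continuous functions are dense in $C([H])$.

We first treat the case in which all weights are positive. Let $F$ be continuous and $K$-invariant, and write $a\in[H]$ as $khH(\Q)$ with $k\in K$ and $h\in H(\R)$. For $j\in\N$ we have $\alpha_jK\subset K$, so $F(\alpha_ja)=F(\alpha_j(h)\Gamma)$, with $\Gamma$ as in (iii). The sequence $\alpha_j(h)$ is polynomial in $j$. By Leibman's theorem~\cite{Lei}, it is equidistributed in $H(\R)/\Gamma$ provided that
\[
\eta(\alpha_jh)=\sum_wj^w\eta_w(h)
\]
is equidistributed modulo $1$ for every character $\eta\neq0$ with $\eta(\Gamma)\subset\Z$. By Weyl's theorem, this holds if $\eta(h)\notin\Q$ for all characters $\eta\neq0$. That is the case for $\nu$-almost every $a$, because $\nu$ projects to Lebesgue measure on the horizontal torus of $H(\R)/\Gamma$. Averaging the identity $\int F\,d\nu=\int F\circ\alpha_j\,d\nu$ over $j$ now gives $\int F\,d\nu=\int F\,dm_H$.

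In general, we induct on $\dim H$. Choose a nonzero central element $X_0\in\mathfrak h_w$, reversing the grading if necessary so that $w\geq0$. By the inductive hypothesis, $\nu$ and $m_H$ agree on functions invariant under $\exp(\A X_0)$. By Fourier analysis on $\A/\Q$, it suffices to compare them on continuous $K$-invariant functions $F$ with $|F|\leq1/2$ and
\begin{equation}\label{vertical}
F(\exp(tX_0)a)=\psi(ct)F(a)\qquad(t\in\A),
\end{equation}
where $c\in\Q$.

Let $H_1$ be the normal subgroup generated by the basis vectors of negative weight. Write $F=F_1+F_2$, where $F_1$ is the average of $F$ over the fibers of $[H]\to[H/H_1]$. The Lie algebra of $H/H_1$ has no negative weights, so its part of weight zero is a nilpotent quotient algebra. This quotient has no nonzero character, and hence vanishes. By the first case, $\int F_1\,d\nu=\int F_1\,dm_H$. It remains to prove that $\int F_2\,d\nu=0$. Note that $F_2$ is continuous, $K$-invariant and bounded by $1$, and satisfies~(\ref{vertical}).

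Let $J$ be large, and fix distinct primes $\ell_1,\dots,\ell_J>\max(J,M)$. Given $k\in\N$, choose $b\in\N$ such that $\ell_j^k$ divides $b+j$ for each $j$, and set $Z_j:=F_2\circ\alpha_{b+j}$. If $j'\neq j$, then $\ell_j\nmid b+j'$, so $Z_{j'}$ is invariant under $K_{\ell_j}$.

The projection of $Z_j$ to the $K_{\ell_j}$-invariant functions in $L^2(m_H)$ has the same norm as the projection of $F_2$ to the $\alpha_{b+j}K_{\ell_j}$-invariant functions. The latter group contains $\exp(\ell_j^{-k}\Z_{\ell_j}X)$ for every basis vector $X$ of negative weight. As $k\to\infty$, the spaces of functions fixed by all of these subgroups decrease to $L^2([H/H_1])$, by Lemma~\ref{mautner}. Since $F_2$ is orthogonal to $L^2([H/H_1])$, the norm of the projection tends to zero. So for large $k$, both the real parts and the imaginary parts of $Z_1,\dots,Z_J$ satisfy the hypothesis of Lemma~\ref{hoeffding} with respect to $m_H$.

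Now define
\[
Z^*(a):=\sup_\theta\Big|\frac1J\sum_{j=1}^Je^{2\pi i\theta(j)}Z_j(a)\Big|,
\]
where $\theta$ ranges over the real polynomials of degree at most $w$. By~(\ref{vertical}), translation by $\exp(tX_0)$ multiplies $Z_j$ by $\psi(ct(b+j)^w)$, which is a phase of this form. Hence $Z^*$ is invariant under $\exp(\A X_0)$, and
\[
\Big|\int F_2\,d\nu\Big|\leq\int Z^*\,d\nu=\int Z^*\,dm_H.
\]
At the cost of an error $O_w(1/J)$, we may restrict the coefficients of $\theta$ to multiples of $J^{-w-1}$. This leaves at most $J^{(w+1)^2}$ phases. Applying Lemma~\ref{hoeffding} to real and imaginary parts gives
\[
\int Z^*\,dm_H\ll_w\Big(\frac{\log J}{J}\Big)^{1/2}.
\]
Let $J\to\infty$.
\end{proof}

\subsection{Laurent polynomial orbits}

\begin{proof}[Proof of Theorem~\ref{equi}]
Let $\mathfrak g=\mathfrak g^{(1)}\supset\mathfrak g^{(2)}\supset\cdots$ be the lower central series. Let $R_D$ be the space of rational Laurent polynomials in $z=(z_1,z_2)$ of degree at most $D$ in each variable, and choose $D$ with $\log h\in\mathfrak g\otimes R_D\otimes\Q_p$. Then $\sum_j\mathfrak g^{(j)}\otimes R_{jD}$ is a finite-dimensional nilpotent Lie algebra over $\Q$, graded by the exponents $w\in\Z^2$. Let $\mathcal G$ be its group, and let $z$ act on the part of weight $w$ by $z^w$. We regard $h$ as an element of $\mathcal G(\Q_p)$. Evaluation at $(1,1)$ is a homomorphism $\mathcal G\to G$ that sends $z\cdot h$ to $h(z)$. So by (ii), it suffices to prove (a) and (b) for the points $(z\cdot h)\mathcal G(\Q)$ of $[\mathcal G]$.

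Let $H\subset\mathcal G$ be a graded subgroup of least dimension for which there exist $\kappa\in\mathcal G(\A)$ and $h'=h_n'\in H(\Q_p)$ with
\begin{equation}\label{close}
\sup_z\dist\big((z\cdot h)\mathcal G(\Q),\kappa(z\cdot h')\mathcal G(\Q)\big)=o(1).
\end{equation}
Such a subgroup exists, since $\mathcal G$ itself qualifies. Statement (a) holds with $Y=\kappa[H]$.

We claim that if $\eta\neq0$ is a character of $H$ of weight $w$, then $w\neq0$ and $\eta(h')\notin\Z_p$ for most $n$. Choose a rational $X\in\mathfrak h_w$ with $\eta(\exp X)=1$. Write $\eta(h')=u+t$ with $u\in\Z_p$ and $t\in\Z[1/p]\cap[0,1)$, and put
\[
h'':=\exp(-uX)\,h'\exp(-tX)\in(\ker\eta)(\Q_p).
\]
If the claim fails, then $w=0$, or else $t=0$ for most $n$. In either case
\[
z\cdot h'=\exp(z^wuX)\,(z\cdot h'')\exp(tX)
\]
in $H(\Q_p)$ for most $n$. Let $\sigma\in H(\A)$ equal $1$ at $p$ and $\exp(-tX)$ at all other places. Since $\exp(-tX)$ is rational and $\sigma$ commutes with $H(\Q_p)$, we get
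\[
(z\cdot h')\mathcal G(\Q)=\exp(z^wuX)\,\sigma\,(z\cdot h'')\mathcal G(\Q).
\]
The first factor lies in $\mathcal G(\Z_p)$, so it tends to the identity uniformly in $z$. The element $\sigma$ stays in the compact set $\exp(-([0,1]\times\widehat\Z)X)$, so it has a limit $\sigma_0$. Thus~(\ref{close}) holds with $\ker\eta$, $\kappa\sigma_0$ and $h''$ in place of $H$, $\kappa$ and $h'$. This contradicts minimality and proves the claim.

Let $\nu$ be the limiting law of $(z\cdot h')H(\Q)$ on $[H]$. It is invariant under $(\Q^*)^2$, because every nonzero rational number lies in $\Z_p^*$ for large $p$. If $\eta\neq0$ is any character of $H$, then the claim shows that, for most $n$,
\[
\eta(z\cdot h')=\sum_wz^w\eta_w(h')=p^{-k}R(z),
\]
where $k\geq1$ and $R$ is a Laurent polynomial over $\Z_p$ of bounded degree that is nonconstant modulo $p$. The average of $\psi(p^{-k}R(z))$ over $z$ is $O(p^{-1/2})$. For $k=1$, this follows by fixing one variable and applying the Weil bound. For $k\geq2$, the average vanishes on each residue class modulo $p$ on which $\nabla R\not\equiv0$, and the other classes have total measure $O(1/p)$. Hence $\int\psi\circ\eta\,d\nu=0$.

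Finally, choose a homomorphism $\Z^2\to\Z$ that does not annihilate any nonzero weight of $\mathfrak h$. For the resulting $\Z$-grading, $H$ has no nonzero character of weight zero. Proposition~\ref{rigid} gives $\nu=m_H$, and (b) follows from~(\ref{close}).
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{4}

We use the inverse theorem of Green, Tao, and Ziegler~\cite{GTZ} in the periodic form due to Manners~\cite{Ma}; see also~\cite{CS}.

\begin{theorem}[Manners]\label{inverse}
For all $s\geq2$ and $\delta>0$ there exist $C>0$ and finitely many nilmanifolds $G(\R)/\Gamma$ with the following property. If $p$ is a large prime and $f:\F_p\to[-1,1]$ satisfies $\|f\|_{U^s}\geq\delta$, then
\[
|\E_{x\in\F_p}f(x)F(g(x)\Gamma)|\geq1/C
\]
for one of these nilmanifolds, a function $F$ on it of Lipschitz norm at most $C$, and a polynomial map $g:\Z\to G(\R)$ of degree at most $C$ with $g(x+p)\Gamma=g(x)\Gamma$ for all $x$.
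\end{theorem}

Define a \emph{nilfactor} to be a group $G$ together with polynomial maps $g=g_n:\Z_p\to G(\Q_p)$ of bounded degree such that, for most $n$, the coset $G(\Z_p)g(x)$ depends only on $x$ modulo $p$. For $F\in C([G])$, we obtain a function $F\circ g$ on $\F_p$ by choosing lifts to $\Z_p$. A different choice changes it by $o(1)$ uniformly. Let $\mathcal N$ be the set of all real-valued sequences $F\circ g$. Since a product of nilfactors is a nilfactor, $\mathcal N$ is a vector space.

\begin{lemma}\label{orth}
Suppose that $f:\F_p\to[-1,1]$ satisfies $\E_xf(x)\phi(x)=o(1)$ for every $\phi\in\mathcal N$. Then $\|f\|_{U^s}=o(1)$ for every $s$.
\end{lemma}
\begin{proof}
If not, apply Theorem~\ref{inverse}. By the Arzel\`a--Ascoli theorem, we may take $G$, $\Gamma$ and $F$ to be independent of $n$. Write $g(0)=\kappa\gamma$ with $\kappa$ bounded and $\gamma\in\Gamma$. Replacing $g$ by $\kappa^{-1}g\gamma^{-1}$, and $F$ by its translate by $\lim\kappa$, we may assume that $g(0)=1$.

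Then $g(p\Z)\subset\Gamma$, so $g$ has rational coefficients. Let $K=\prod_\ell K_\ell$ be as in (iii). For $\ell\neq p$ we have $g(\Z)\subset K_\ell$, since $p\Z$ is dense in $\Z_\ell$. Multiplying on the right by the rational element $g(x)^{-1}$, we see that the point $g(x)\Gamma$ of $K\backslash[G]$ is also represented by $g(x)^{-1}\in G(\Q_p)$. By periodicity and continuity, $(G,g^{-1})$ is a nilfactor. So the real and imaginary parts of $F(g(x)\Gamma)$ lie in $\mathcal N$, a contradiction.
\end{proof}

The remaining step is to discard an error that is small in $L^1$. As in Green and Tao's proof of Szemer\'edi's theorem by arithmetic regularity~\cite{GT}, we do this by inserting a weight.

\begin{proof}[Proof of Theorem~\ref{main2}]
Suppose that the theorem fails for some $m,d,\ve$. Then there is a sequence of counterexamples with $\Lambda(1_{A_0},\dots,1_{A_m})\to0$. Each has at least one solution, so $p\to\infty$. After a change of variables, we may assume that $P_0=0$. In this proof, $\|f\|_q$ denotes $\lim(\E_x|f(x)|^q)^{1/q}$.

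Choose elements of $\mathcal N$ whose distances from $1_{A_i}$ in $\|\cdot\|_2$ tend to the infimum. We may truncate them to take values in $[0,1]$. They form a Cauchy sequence by the parallelogram law, and a diagonal argument produces a limit $\phi_i:\F_p\to[0,1]$. The difference $1_{A_i}-\phi_i$ is orthogonal to $\mathcal N$. By Lemma~\ref{orth} and Theorem~\ref{control},
\begin{equation}\label{zero}
\Lambda(\phi_0,\dots,\phi_m)=o(1).
\end{equation}

Let $(G,g)$ be any nilfactor. Lift the coefficients of the $P_i$ to $\Z$, and apply Theorem~\ref{equi} to the map
\[
(x,y)\mapsto\big(g(x+P_0(y)),\dots,g(x+P_m(y))\big).
\]
We obtain a homogeneous set $Y\subset[G]^{m+1}$ which contains every limit of such tuples with $x,y\in\Z_p^*$, and which satisfies
\begin{equation}\label{count}
\lim\Lambda(F_0\circ g,\dots,F_m\circ g)=\int\prod_{i=0}^mF_i(b_i)\,dm_Y(b)
\end{equation}
for all $F_i\in C([G])$. In particular, each marginal of $m_Y$ is the limiting law of $g(x)G(\Q)$.

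Set $\tau:=\ve/4$ and $\gamma:=(\tau/2)^{m+1}$. Choose $\sigma>0$ so small that
\[
\sigma+2\sqrt\sigma\leq\tau\quad\text{and}\quad(m+1)\sqrt\sigma\leq\gamma/2.
\]
Choose a nilfactor $(G,g)$ and continuous functions $F_i:[G]\to[0,1]$ with $\|\phi_i-F_i\circ g\|_1\leq\sigma$, and let $Y$ be the associated homogeneous set. Let $\beta$ be a probability measure on $L_Y$ with bounded density and compact support. We take the support so close to the identity that $|F_i(l_iu)-F_i(u)|\leq\tau/2$ for all $l$ in the support, all $u\in[G]$ and all $i$. For $a\in Y$, the image of $\beta$ under $l\mapsto la$ has a density $w_a$ with respect to $m_Y$. Since $Y$ is a compact quotient of $L_Y$ by a discrete subgroup, there is a constant $W$ with $w_a\leq W$ for all $a$.

Next choose $0<\sigma'\leq\sigma$ with $(m+1)W\sigma'<\gamma/2$. Choose a second nilfactor $(G',g')$ and continuous $F_i':[G']\to[0,1]$ with $\|\phi_i-F_i'\circ g'\|_1\leq\sigma'$. By taking a product, we may assume that there is a projection $\pi:G'\to G$ with $\pi g'=g$. Let $Y'$ be the homogeneous set of $(G',g')$. By~(\ref{count}), $\pi$ sends $m_{Y'}$ to $m_Y$. Hence $\pi Y'=Y$ and $\pi L_{Y'}=L_Y$. By~(\ref{zero}) and~(\ref{count}),
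\begin{equation}\label{upper}
\int w_a(\pi b)\prod_{i=0}^mF_i'(b_i)\,dm_{Y'}(b)\leq(m+1)W\sigma'<\gamma/2
\end{equation}
for every $a\in Y$.

Put $e_i:=|F_i'-F_i\circ\pi|$, and for $a'\in Y'$ define
\[
E_i(a'):=\int w_{\pi a'}(\pi b)\,e_i(b_i)\,dm_{Y'}(b).
\]
We claim that $E_i$ is continuous, depends only on the coordinate $a_i'$, and has mean at most $2\sigma$. Let $\bar e_i(b)$ be the average of $e_i(b_i)$ over the fiber of $Y'\to Y$ through $b$. By (ii), $\bar e_i$ is continuous, and the fiber is the orbit of $b$ under $L_{Y'}\cap\ker\pi$. The invariant measure on this fiber projects, in the $i$th coordinate, to the invariant measure on the orbit of $b_i$ under the projected group. So $\bar e_i(b)$ depends only on $b_i$. Using a section, lift $\beta$ to a compactly supported probability measure $\beta'$ on $L_{Y'}$. Then
\[
E_i(a')=\int\bar e_i(la')\,d\beta'(l).
\]
Since $L_{Y'}$ acts coordinatewise and preserves $m_{Y'}$, and $e_i(b_i)$ has mean at most $\sigma+\sigma'$, the claim follows. We regard $E_i$ as a function of $a_i'$, and extend it to a nonnegative continuous function on $[G']$.

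Now delete from each $A_i$ the element $0$ and every $x$ for which
\[
F_i\circ g(x)<\tau\quad\text{or}\quad E_i\circ g'(x)>\sqrt\sigma.
\]
Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $1$ up to $\tau$, and equal to $0$ beyond $2\tau$. Since $\chi\circ F_i\circ g\in\mathcal N$, the first condition removes a set of limiting density at most
\[
\|1_{A_i}\cdot(\chi\circ F_i\circ g)\|_1=\|\phi_i\cdot(\chi\circ F_i\circ g)\|_1\leq2\tau+\sigma.
\]
By Markov's inequality, the second removes a set of limiting density at most $2\sqrt\sigma$. So for most $n$, fewer than $\ve p$ elements have been deleted from each $A_i$.

By assumption, some solution $(x,y)$ survives, and it has $x\neq0$. The corresponding tuples $(g'(x+P_i(y))G'(\Q))_i$ converge to a point $a'\in Y'$ with $F_i(\pi a_i')\geq\tau$ and $E_i(a_i')\leq\sqrt\sigma$ for every $i$. By the choice of $\beta$, we have $\prod_iF_i(b_i)\geq\gamma$ for almost every $b\in Y$ with $w_{\pi a'}(b)>0$. Therefore
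\[
\int w_{\pi a'}(\pi b)\prod_{i=0}^mF_i'(b_i)\,dm_{Y'}(b)\geq\gamma-\sum_{i=0}^mE_i(a_i')\geq\gamma/2.
\]
This contradicts~(\ref{upper}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
D.~Altman and M.~Sawhney.
\newblock On polynomial progressions via transference.
\newblock Preprint, arXiv:2506.13010.

\bibitem{Be}
V.~Bergelson.
\newblock Weakly mixing {PET}.
\newblock {\em Ergodic Theory Dynam. Systems}, 7(3):337--349, 1987.

\bibitem{BL}
V.~Bergelson and A.~Leibman.
\newblock Polynomial extensions of van der {W}aerden's and {S}zemer\'edi's theorems.
\newblock {\em J. Amer. Math. Soc.}, 9(3):725--753, 1996.

\bibitem{BC}
J.~Bourgain and M.-C. Chang.
\newblock Nonlinear {R}oth type theorems in finite fields.
\newblock {\em Israel J. Math.}, 221(2):853--867, 2017.

\bibitem{BDG}
J.~Bri\"et, Z.~Dvir, and S.~Gopi.
\newblock Outlaw distributions and locally decodable codes.
\newblock {\em Theory Comput.}, 15, 2019.

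\bibitem{CS}
P.~Candela and B.~Szegedy.
\newblock Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds.
\newblock {\em J. Reine Angew. Math.}, 789:1--42, 2022.

\bibitem{DLS}
D.~Dong, X.~Li, and W.~Sawin.
\newblock Improved estimates for polynomial {R}oth type theorems in finite fields.
\newblock {\em J. Anal. Math.}, 141(2):689--705, 2020.

\bibitem{EL}
M.~Einsiedler and E.~Lindenstrauss.
\newblock Rigidity properties for commuting automorphisms on tori and solenoids.
\newblock {\em Ergodic Theory Dynam. Systems}, 42(2):691--736, 2022.

\bibitem{Fr}
N.~Frantzikinakis.
\newblock The structure of strongly stationary systems.
\newblock {\em J. Anal. Math.}, 93:359--388, 2004.

\bibitem{Gr}
B.~Green.
\newblock A {S}zemer\'edi-type regularity lemma in abelian groups, with applications.
\newblock {\em Geom. Funct. Anal.}, 15(2):340--376, 2005.

\bibitem{GT}
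B.~Green and T.~Tao.
\newblock An arithmetic regularity lemma, an associated counting lemma, and applications.
\newblock In {\em An irregular mind}, pages 261--334. J\'anos Bolyai Math. Soc., 2010.

\bibitem{GTZ}
B.~Green, T.~Tao, and T.~Ziegler.
\newblock An inverse theorem for the {G}owers {$U^{s+1}[N]$}-norm.
\newblock {\em Ann. of Math. (2)}, 176(2):1231--1372, 2012.

\bibitem{Ho}
G.-D. Hong.
\newblock On weighted multilinear polynomial averages in finite fields.
\newblock Preprint.

\bibitem{HL}
G.-D. Hong and Z.~L. Lim.
\newblock Three term rational function progressions in finite fields.
\newblock arXiv:2401.01137.

\bibitem{KT}
J.~Katz and L.~Trevisan.
\newblock On the efficiency of local decoding procedures for error-correcting codes.
\newblock In {\em Proc. 32nd ACM Symposium on Theory of Computing}, pages 80--86, 2000.

\bibitem{KSV}
D.~Kr\'al', O.~Serra, and L.~Vena.
\newblock A removal lemma for systems of linear equations over finite fields.
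\newblock {\em Israel J. Math.}, 187:193--207, 2012.

\bibitem{Ku}
B.~Kuca.
\newblock Further bounds in the polynomial {S}zemer\'edi theorem over finite fields.
\newblock {\em Acta Arith.}, 198(1):77--108, 2021.

\bibitem{Lei}
A.~Leibman.
\newblock Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold.
\newblock {\em Ergodic Theory Dynam. Systems}, 25(1):201--213, 2005.

\bibitem{Le}
M.~Lewko.
\newblock An improved non-linear {R}oth-type theorem in finite fields.
\newblock Preprint, arXiv:2604.27501.

\bibitem{Li}
Z.~L. Lim.
\newblock Uniform nonlinear {S}zemer\'edi theorem for corners in finite fields.
\newblock Preprint.

\bibitem{Ma}
F.~Manners.
\newblock Periodic nilsequences and inverse theorems on cyclic groups.
\newblock arXiv:1404.7742.

\bibitem{Mo}
C.~C. Moore.
\newblock The {M}autner phenomenon for general unitary representations.
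\newblock {\em Pacific J. Math.}, 86(1):155--169, 1980.

\bibitem{P1}
S.~Peluse.
\newblock Three-term polynomial progressions in subsets of finite fields.
\newblock {\em Israel J. Math.}, 228(1):379--405, 2018.

\bibitem{P2}
S.~Peluse.
\newblock On the polynomial {S}zemer\'edi theorem in finite fields.
\newblock {\em Duke Math. J.}, 168(5):749--774, 2019.

\bibitem{PR}
V.~Platonov and A.~Rapinchuk.
\newblock {\em Algebraic groups and number theory}.
\newblock Academic Press, Boston, 1994.

\bibitem{Ra}
M.~S. Raghunathan.
\newblock {\em Discrete subgroups of {L}ie groups}.
\newblock Springer-Verlag, New York-Heidelberg, 1972.

\bibitem{Sh}
A.~Shapira.
\newblock A proof of {G}reen's conjecture regarding the removal properties of sets of linear equations.
\newblock {\em J. Lond. Math. Soc. (2)}, 81(2):355--373, 2010.

\end{thebibliography}

\end{document}
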